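\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\usepackage[left=2.7cm,right=2.7cm,top=3cm,bottom=3cm]{geometry}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Hc}{{\mathcal H}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title[Monotonicity and Liouville theorems in half-spaces]{Monotonicity and Liouville theorems for quasilinear elliptic equations in half-spaces of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35J92, 35J61, 35B06, 35B53}

\begin{document}

\begin{abstract}
Let $p>1$ and let $f$ be a positive nonlinearity with a mild condition at zero. We prove that positive Dirichlet solutions of $-\Delta_pu=f(u)$ in a half-space that are bounded on strips are monotone, and that they exist if and only if $f$ is integrable. This gives the Liouville theorem for $f(u)=u^q$ for all exponents and dimensions. For $p=2$ the method proves the half-space conjecture of Berestycki, Caffarelli and Nirenberg when $f(0)\ge0$. Boundedness on strips cannot be dropped: $-\Delta u=u^2$ has a positive, non-monotone Dirichlet solution in $\R^N_+$ for $N\ge16$.
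\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statement of the main results}

We study the problem
\begin{equation}\label{P}
\begin{cases}
-\Delta_pu=-\operatorname{div}A(\nabla u)=f(u)&\text{in }\R^N_+,\\
u>0&\text{in }\R^N_+,\\
u=0&\text{on }\partial\R^N_+,
\end{cases}
\end{equation}
where $N\ge2$, $1<p<\infty$ and $A(\xi)=|\xi|^{p-2}\xi$. Points of $\R^N_+$ are written $X=(x',y)$ with $y>0$. Solutions are weak solutions of class $C^1(\overline{\R^N_+})$. We put $\Sigma_\lambda=\R^{N-1}\times(0,\lambda)$ and call $u$ \emph{bounded on strips} if it is bounded in every $\Sigma_\lambda$. This is the case if $u$ or $\nabla u$ is bounded. We ask whether $u$ must increase with $y$, and for which $f$ it can exist.

For $p=2$, monotonicity goes back to Dancer \cite{Dan} and to Berestycki, Caffarelli and Nirenberg \cite{BCN2}. For $f(u)=u^q$ and every $q>1$, bounded solutions were excluded by Chen, Lin and Zou \cite{CLZ}. Monotone solutions, and hence those bounded on strips, were excluded by Dupaigne, Sirakov and Souplet \cite{DSS}. Li and Souplet \cite{LS} extended this to $f(t)/t$ nondecreasing. For general $f\ge0$, the classification results of \cite{FV,DF,BF} need $N\le11$.

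For $p\ne2$ the known results concern solutions with bounded gradient. Farina, Montoro and Sciunzi \cite{FMS2} proved monotonicity for power-type $f$ when $2<p<3$, and for $f(t)\ge ct^{p-1}$ near zero when $p>2$. In the first case they also obtained one-dimensional symmetry of bounded solutions for $N=3$. In \cite{FMS3} they proved monotonicity for all $p>2$ when $f(t)/t^{p-1}$ has a finite limit at zero. For $p<2$ see \cite{FMS1,FMRS}. The resulting Liouville theorems for $f(u)=u^q$ rest on stability, and stop at an exponent $q_c(N-1,p)$ that is finite in high dimension. Galakhov and Salieva \cite{GS} recently reached this exponent without assuming $u$ bounded, and left the range $q\ge q_c(N-1,p)$ open.

Let $F(t)=\int_0^tf$. Our assumption is the following.
\begin{itemize}
\item[$(H)$] $f\in C([0,\infty))$ is positive and locally Lipschitz in $(0,\infty)$, and at least one of these conditions holds:
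\[
(f_1)\quad\limsup_{t\to0^+}\frac{f(t)}{t^{p-1}}<\infty,\qquad\qquad
(f_2)\quad\limsup_{t\to0^+}\frac{F(t)}{t^p}>0 .
\]
\end{itemize}
One of $(f_1)$, $(f_2)$ holds automatically if $f$ is nondecreasing near zero, if $f(t)/t^{p-1}$ has a limit in $[0,\infty]$, or if $p\le2$ and $f$ is Lipschitz near zero. So $(H)$ contains the classes of \cite{FMS2,FMS3} described above.

\begin{theorem}\label{T1}
Let $p>1$ and $N\ge2$, and assume $(H)$. Let $u$ be a solution of \eqref{P} that is bounded on strips.
\begin{itemize}
\item[(i)] We have $u_y\ge0$. If $p>\frac{2N+2}{N+2}$, in particular if $p\ge2$, then $u_y>0$ and $u\in C^2(\R^N_+)$.
\item[(ii)] As $y\to\infty$, $u(x',y)\to\infty$ uniformly in $x'$. Moreover $\int_0^\infty f<\infty$.
\end{itemize}
\end{theorem}

Part (ii) gives an exact existence criterion, with no restriction on the dimension.

\begin{corollary}\label{C1}
Assume $(H)$. Problem \eqref{P} has no bounded solution. It has a solution bounded on strips if and only if $\int_0^\infty f<\infty$. In particular, for $f(u)=u^q$ it has no solution bounded on strips, for any $p>1$, $q>0$ and $N\ge2$.
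\end{corollary}

For $p=2$ and $f$ of arbitrary sign, it was conjectured in \cite{BCN2} that a bounded solution satisfies $f(\sup u)=0$ and is therefore one-dimensional. Without structural conditions on $f$ this was known for $N\le3$, see \cite{BCN2,FV}. A variant of the proof of Theorem \ref{T1} gives the following.

\begin{theorem}\label{T2}
Let $p=2$ and $N\ge2$, let $f$ be locally Lipschitz on $[0,\infty)$, and let $u$ be a bounded solution of \eqref{P}. Assume that $f(0)\ge0$ or, more generally, that $u_y\ge0$. Then $f(\sup u)=0$ and $u$ depends only on $y$.
\end{theorem}

One would like to remove boundedness on strips altogether. For $p=2$ and $f(u)=u^q$ this is the Liouville problem for the Lane--Emden equation in a half-space, solved by Gidas and Spruck \cite{GSp} for $1<q\le\frac{N+2}{N-2}$. All its solutions are monotone if $N=2$ \cite{FS}, or under a directional boundedness condition \cite{SV}. The general case is recorded as open in \cite{LS}. The answer is negative.

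\begin{theorem}\label{T3}
For every $N\ge16$ there is $u\in C^\infty(\overline{\R^N_+})$ such that
\[
-\Delta u=u^2\ \text{ and }\ u>0\ \text{ in }\R^N_+,\qquad u=0\ \text{ on }\partial\R^N_+ .
\]
It is unbounded in $\Sigma_3$. It tends to zero as $y\to\infty$, so it is not monotone in $y$.
\end{theorem}

\begin{remark}
Our counterexample is for $p=2$. We do not know whether there is one for $p\ne2$, nor what the least dimension is. We also do not decide whether the unbounded solutions allowed by Theorem \ref{T1} are one-dimensional, or whether the condition at zero in $(H)$ can be omitted. That condition is used only in Lemma \ref{small}, and is not needed if $\inf_{x'}u(x',1)>0$.
\end{remark}

Section \ref{scheme} outlines the arguments, and Sections \ref{known} and \ref{prelim} collect the tools. Theorem \ref{T1} and Corollary \ref{C1} are proved in Sections \ref{mono} and \ref{profile}, Theorem \ref{T2} in Section \ref{bcn}, and Theorem \ref{T3} in Section \ref{example}.

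\section{Scheme of the proofs}\label{scheme}

\begin{itemize}
\item[(i)] Where $u$ is small, we normalize it as in \cite{FMS3} and find that it is close to a multiple of $y$. Elsewhere its horizontal translates are compact.

\item[(ii)] In the moving plane procedure we exclude regions of local symmetry, an idea taken from \cite{FMRS}. It follows that $u$ can exceed its reflection only where $\nabla u$ is small. There the equation itself supplies a Poincar\'e inequality, and no weighted Sobolev space is needed. High powers are used as test functions, as in \cite{FMS1,FMS2}.

\item[(iii)] The main step is to show that the profile $\bar u(x')=\lim_{y\to\infty}u(x',y)$ is constant. We compare $u$ with $\inf_{|h|\le\varphi(y)}\bar u(x'+h)$. Convolutions with a variable radius are due to Caffarelli \cite{Ca}, and a comparison with $\bar u$ on finite strips, by affine interpolation, appears in \cite{LS}. Here $\varphi$ varies in a direction in which $\bar u$ does not. As a result, Caffarelli's condition $\varphi\varphi''\ge C(\varphi')^2$ is replaced by $\varphi\varphi''\ge C(\varphi')^4$, and $\varphi$ can vanish at a finite height. For Theorem \ref{T2}, the Harnack inequality replaces the sign of $f$.

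\item[(iv)] The solution of Theorem \ref{T3} lives on $\R^{10}\times\R^6_+$. For each $x\in\R^{10}$ it is close to two standard bubbles in $\R^6_+$ of width $\mu(x)$. Their interaction outweighs that with the boundary, and this leads to $-\Delta\mu=K\mu^3$ with $K>0$. In $\R^{10}$ this equation has small positive solutions that vanish at infinity. The gluing follows the pattern of del Pino, Musso and Pacard \cite{DMP}. The same competition between bubbles and boundary governs the parabolic construction in \cite{CDM}.
\end{itemize}

\section{Some known results}\label{known}

\begin{theorem}[\cite{Di,To,Li,CM}]\label{reg}
Let $-\Delta_pv=g$ in a ball of radius $2$, or in a half-ball of radius $2$ with $v=0$ on the flat part. Assume $|v|+|g|\le K$. Then $v$ is bounded in $C^{1,\alpha}$ on the concentric (half-)ball of radius $1$, with $\alpha$ and the bound depending only on $p,N,K$. In the interior, $A(\nabla v)\in W^{1,2}_{loc}$, so $g=0$ a.e.\ on $\{\nabla v=0\}$. If $g$ is locally Lipschitz, then $v$ is $C^2$ on $\{\nabla v\ne0\}$.
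\end{theorem}

\begin{theorem}[\cite{Va,Tr}]\label{smp}
Let $v\ge0$ be a $C^1$ function on a domain.
\begin{itemize}
\item[(a)] If $-\Delta_pv\ge0$ and $v\not\equiv0$, then $v>0$. If $v$ is $C^1$ up to a boundary point with an interior ball and vanishes there, its inner normal derivative there is positive.
\item[(b)] If $|\Delta_pv|\le Kv^{p-1}$ in $B_{2r}$ with $r\le1$, then $\sup_{B_r}v\le C(p,N,K)\inf_{B_r}v$.
\end{itemize}
Moreover, a bounded nonnegative weak subsolution of $-\Delta_pv=Kv^{p-1}$ in $B_2$ satisfies $\sup_{B_1}v\le C(p,N,K,s)\|v\|_{L^s(B_2)}$ for every $s>0$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 3.1]{KSZ}}]\label{ksz}
A nonnegative $p$-harmonic function in $\R^N_+$ that vanishes continuously on $\partial\R^N_+$ is a multiple of $y$.
\end{theorem}

\begin{theorem}[\cite{DS}]\label{ds}
Let $p>\frac{2N+2}{N+2}$. Let $v$ be a $C^1$ solution of $-\Delta_pv=f(v)$ in a domain, with $f$ positive and locally Lipschitz on the range of $v$. If $v_y\ge0$, then $v_y>0$ or $v_y\equiv0$.
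\end{theorem}

\begin{theorem}[\cite{BCN1,BCN2}]\label{bcnknown}
Let $p=2$, let $f$ be locally Lipschitz on $[0,\infty)$, and let $u$ be a bounded solution of \eqref{P}. If $f(0)\ge0$, then $u_y>0$. If $f(\sup u)\le0$, then $u$ depends only on $y$.
\end{theorem}

\begin{theorem}[\cite{BE}, {\cite[Section 9]{QS}}]\label{bubble}
\ \begin{itemize}
\item[(a)] The function $U(\zeta)=24(1+|\zeta|^2)^{-2}$ solves $-\Delta U=U^2$ in $\R^6$. The operator $-\Delta-2U$ on $L^2(\R^6)$ has exactly one negative eigenvalue $-\kappa^2$. It is simple, and its eigenfunction $Z$ is radial and decays exponentially with its derivatives. The operator is nonnegative on $Z^\perp$. Its kernel is spanned by $2U+\zeta\cdot\nabla U$ and $\partial_1U,\dots,\partial_6U$.
\item[(b)] The radial solution of $-\Delta V=V^3$ in $\R^{10}$ with $V(0)=1$ is positive and decreasing, and $rV(r)\to\sqrt7$ as $r\to\infty$.
\end{itemize}
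\end{theorem}

\section{Preliminary results}\label{prelim}

In Sections \ref{prelim}--\ref{profile} we assume $(H)$, and $u$ is a solution of \eqref{P} bounded on strips. We write $p'=p/(p-1)$.

\begin{lemma}\label{slide}
Let $t,m>0$ satisfy
\begin{equation}\label{tm}
F(t)-F(s)\ge m(t-s)\qquad\text{for }0\le s\le t,
\end{equation}
and put $R=2Np'F(t)^{1/p'}/m$. Suppose that $u>t$ on some closed ball of radius $R$ contained in $\R^N_+$. Then $u\ge t$ in $\{y\ge R\}$, and $u_y^p\ge F(t)/2$ on $\partial\R^N_+$.
\end{lemma}

\begin{proof}
Let $P(s)=F(t)-F(s)-\frac m2(t-s)$, so that $\frac m2(t-s)\le P(s)\le F(t)$ and $P(0)\ge F(t)/2$. The solution of $g'=P(g)^{1/p}$, $g(0)=0$, reaches $t$ with zero slope at a time
\[
T\le p'(2/m)^{1/p}t^{1/p'}\le R/N .
\]
Extend $g$ by $t$ after $T$. For $Y$ with $Y_N>R$, put $\underline u(X)=g(R-|X-Y|)$ on $\overline{B_R(Y)}$. In the annulus $R-T<|X-Y|<R$,
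\[
\Delta_p\underline u+f(\underline u)=\frac{f(\underline u)}p+\frac m{2p'}-\frac{N-1}{|X-Y|}P(\underline u)^{1/p'}>0 .
\]
Suppose that $u\ge\underline u$, with equality at $X$. Since $u>0$, the point $X$ is interior and $\nabla u(X)=\nabla\underline u(X)$. If $X$ is in the annulus, this gradient is nonzero and both functions are $C^2$ near $X$. Then $\Delta_pu\ge\Delta_p\underline u>-f(u)$ at $X$, which is false. Otherwise $X\in\overline{B_{R-T}(Y)}$ and $\nabla u(X)=0$, which contradicts Theorem \ref{smp}(a) for $u-t$ in that ball.

So the set of centres $Y$ for which $u>\underline u$ on $\overline{B_R(Y)}$ is open and closed in $\{Y_N>R\}$. It is nonempty by assumption. Hence $u(Y)>t$ for all $Y_N>R$. Letting $Y_N\downarrow R$ gives $u(x',y)\ge g(y)$ for $y\le R$, and the boundary estimate follows.
\end{proof}

By Theorem \ref{reg}, $u$ is bounded in $C^{1,\alpha}$ on each strip. Let $\Hc$ be the closure in $C^1_{loc}(\overline{\R^N_+})$ of the set of horizontal translates of $u$. It is compact, invariant under horizontal translations, and bounded in $C^{1,\alpha}$ on each strip. By Theorem \ref{smp}(a), an element $v$ of $\Hc$ is either zero or a solution of \eqref{P} with $v_y>0$ on the boundary.

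\begin{lemma}\label{small}
If $v_n\in\Hc\setminus\{0\}$ and $\alpha_n=v_n(0,1)\to0$, then $v_n/\alpha_n\to y$ in $C^1_{loc}(\overline{\R^N_+})$.
\end{lemma}

\begin{proof}
Every limit point of $v_n$ is zero, so $0\in\Hc$. We first show that $(f_2)$ fails. Otherwise $F(\tau)\ge c\tau^p$ for some arbitrarily small $\tau$. Put $m=F(\tau)/(2\tau)$, and let $t\in(0,\tau]$ maximize $F(s)-ms$ on $[0,\tau]$. Then \eqref{tm} holds, and $R\le4Np'\tau F(\tau)^{-1/p}$ is bounded independently of $\tau$. For small $\tau$, Lemma \ref{slide} gives $u\ge t$ in $\{y\ge R\}$, contradicting $0\in\Hc$.

Thus $F(t)=o(t^p)$ and $(f_1)$ holds. On each strip, $z_n=v_n/\alpha_n$ satisfies
\[
-\Delta_pz_n=g_n:=\alpha_n^{1-p}f(v_n),\qquad0\le g_n\le Cz_n^{p-1}.
\]
In a bounded subset of $\R^N_+$, a point at height $y$ is joined to $(0,1)$ by $O(1+|\log y|)$ Harnack balls. So $z_n\le Cy^{-\gamma}$ there, with $C$ and $\gamma$ independent of $n$. The extension of $z_n$ by zero is therefore a subsolution that is locally bounded in $L^{1/(2\gamma)}$. By Theorems \ref{smp} and \ref{reg}, along a subsequence $z_n\to z$ in $C^1_{loc}(\overline{\R^N_+})$ and $g_n\to g$ weakly-$*$ in $L^\infty_{loc}$, with $-\Delta_pz=g$.

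Now $g_n\nabla z_n=\nabla\big(\alpha_n^{-p}F(\alpha_nz_n)\big)$ tends to zero in distributions, so $g\nabla z=0$. Also $g=0$ a.e.\ on $\{\nabla z=0\}$. Hence $g=0$, and $z=y$ by Theorem \ref{ksz}.
\end{proof}

\begin{corollary}\label{start}
\ \begin{itemize}
\item[(a)] There is $\lambda_0>0$ such that $u_y>0$ in $\Sigma_{\lambda_0}$.
\item[(b)] For each $L>0$ there is $\sigma>0$ such that $v_y>0$ on $\{0\}\times[0,L]$ whenever $v\in\Hc$ and $0<v(0,1)\le\sigma$.
\end{itemize}
\end{corollary}

\begin{proof}
Part (b) is immediate from Lemma \ref{small}. If (a) failed, we would have translates $v_n\to v$ and $y_n\to0$ with $\partial_yv_n(0,y_n)\le0$. If $v\ne0$, this contradicts $v_y(0,0)>0$. If $v=0$, it contradicts (b).
\end{proof}

\section{A weak comparison principle in strips. Proof of Theorem \ref{T1}(i)}\label{mono}

\begin{proposition}\label{wcp}
Given $0<c_0<K$, there is $\tau_0=\tau_0(p,N,f,c_0,K)>0$ with the following property. Let $\lambda\le K$, and let $v_1,v_2\in C^1(\overline{\Sigma_\lambda})$ be nonnegative solutions of $-\Delta_pv=f(v)$ with $v_i+|\nabla v_i|\le K$. Assume that $v_1\le v_2$ on $\partial\Sigma_\lambda$, and that
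\[
v_2\ge c_0\quad\text{and}\quad|\nabla v_1|\le\tau_0\qquad\text{on }\{v_1>v_2\}.
\]
Then $v_1\le v_2$ in $\Sigma_\lambda$.
\end{proposition}

\begin{proof}
Let $w=(v_1-v_2)^+$ and $\eta=e^{-\theta|x'|}$ with $0<\theta\le1$. Put
\[
\mathcal E=\big(A(\nabla v_1)-A(\nabla v_2)\big)\cdot\nabla w,\qquad I=\int_{\Sigma_\lambda}w^{N+1}\eta,\qquad J=\int_{\Sigma_\lambda}\mathcal Ew^{N-1}\eta .
\]
On $\{w>0\}$ we have $\mathcal E\ge c\rho|\nabla w|^2$ and $|A(\nabla v_1)-A(\nabla v_2)|\le C\rho|\nabla w|$, where $\rho=(|\nabla v_1|+|\nabla v_2|)^{p-2}$. Let $k=\min\{p,2\}$ and $\tau_0\le1$. Treating $p\ge2$ and $p<2$ separately, we get on this set
\[
|\nabla v_1|^{p-1}|\nabla w|\le C\tau_0^{(p-1)/2}\mathcal E^{1/2},\qquad|A(\nabla v_1)-A(\nabla v_2)|\le C\mathcal E^{1-1/k}.
\]
Test the equation of $v_1$ with $w^{N+1}\eta$. Since $f\ge c>0$ on $[c_0,K]$,
\[
cI\le C\tau_0^{(p-1)/2}(IJ)^{1/2}+\tau_0^{p-1}I .
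\]
So $I\le C\tau_0^{p-1}J$ if $\tau_0$ is small.

Next test the difference of the equations with $w^N\eta$. Since $f$ is Lipschitz on $[c_0,K]$, Young's inequality gives
\[
NJ\le CI+C\theta\int\mathcal E^{1-1/k}w^N\eta\le CI+J+C\int(\theta w)^kw^{N-1}\eta .
\]
Distinguishing $w\ge\theta$ from $w<\theta$, we see that $(\theta w)^kw^{N-1}\le w^{N+1}+\theta^{N+1}$. As $\int\eta\le C\theta^{1-N}$, we obtain $J\le C(I+\theta^2)$. For small $\tau_0$, independent of $\theta$, the two estimates give $I\le\theta^2$. Letting $\theta\to0$ yields $w=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(i)]
Write $v_\lambda(x',y)=v(x',2\lambda-y)$ and
\[
\bar\lambda=\sup\{\lambda:\ u\le u_\mu\text{ in }\Sigma_\mu\text{ for all }\mu\le\lambda\}.
\]
By Corollary \ref{start}(a), $\bar\lambda>0$. Suppose that $\bar\lambda<\infty$. Every $v\in\Hc$ then satisfies $v\le v_{\bar\lambda}$ in $\Sigma_{\bar\lambda}$.

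\smallskip
\emph{Step 1. There is $c_0>0$ such that, for $v\in\Hc\setminus\{0\}$, $\lambda\in[\bar\lambda,\bar\lambda+1]$ and $X\in\Sigma_\lambda$, the inequality $v(X)\ge v_\lambda(X)$ implies $v_\lambda(X)\ge c_0$.}

We may take $X=(0,y)$. Corollary \ref{start}(b) with $L=2\bar\lambda+2$ gives $v(0,1)>\sigma$. The set $\{v\in\Hc:v(0,1)\ge\sigma\}$ is compact and consists of positive functions. They have a common positive lower bound on $\{0\}\times[\bar\lambda,L]$.

\smallskip
\emph{Step 2. For $v\in\Hc\setminus\{0\}$, the set $E=\{X\in\Sigma_{\bar\lambda}:v=v_{\bar\lambda},\ \nabla v\ne0\}$ is empty.}

At a point of $E$ we have $\nabla v=\nabla v_{\bar\lambda}\ne0$. Nearby both functions are $C^2$, and $v_{\bar\lambda}-v\ge0$ solves a linear uniformly elliptic equation with bounded coefficients. By the strong maximum principle, $E$ is open, and so $\nabla v=0$ on $\partial E\cap\Sigma_{\bar\lambda}$. By Step 1, $v\ge c_0$ on $E$. Hence $E$ stays away from $\{y=0\}$ and $f(v)\ge c>0$ on $E$. On $\overline E\cap\{y=\bar\lambda\}$ the identity $\nabla v=\nabla v_{\bar\lambda}$ gives $v_y=0$.

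The field $A(\nabla v)$ is continuous, belongs to $W^{1,2}_{loc}$, and vanishes on $\partial E\cap\Sigma_{\bar\lambda}$. So $\mathbf 1_EA(\nabla v)\in W^{1,2}_{loc}(\Sigma_{\bar\lambda})$, with divergence $-\mathbf 1_Ef(v)$. Its last component vanishes continuously on $\partial\Sigma_{\bar\lambda}$. Integrating against $\eta=e^{-\theta|x'|}$, we find
\[
c\int_E\eta\le\int_Ef(v)\eta=\int_EA(\nabla v)\cdot\nabla\eta\le C\theta\int_E\eta .
\]
For small $\theta$ this forces $E=\emptyset$.

\smallskip
\emph{Step 3. The supremum of $|\nabla u|$ over $\Sigma_\lambda\cap\{u>u_\lambda\}$ tends to zero as $\lambda\downarrow\bar\lambda$.}

Otherwise there are $\lambda_n\downarrow\bar\lambda$, translates $v_n\to v$, and $y_n<\lambda_n$ with $y_n\to\bar y$, such that
\[
v_n(0,y_n)>v_n(0,2\lambda_n-y_n)\ge c_0,\qquad|\nabla v_n(0,y_n)|\ge c>0 .
\]
At $X=(0,\bar y)$ we get $v=v_{\bar\lambda}\ge c_0$ and $\nabla v\ne0$. So $\bar y>0$, and $\bar y=\bar\lambda$ by Step 2. The mean value theorem gives $v_y(X)\le0$, while $v\le v_{\bar\lambda}$ gives $v_y(X)\ge0$. Thus $\nabla v(X)=\nabla v_{\bar\lambda}(X)\ne0$. Near $X$, the function $v_{\bar\lambda}-v$ solves a linear uniformly elliptic equation, and it is positive in $\Sigma_{\bar\lambda}$ by Step 2. It vanishes at $X$ together with its gradient, which contradicts Hopf's lemma.

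\smallskip
\emph{Step 4. Conclusion.} By Steps 1 and 3, Proposition \ref{wcp} applies to $u$ and $u_\lambda$ for all $\lambda>\bar\lambda$ close to $\bar\lambda$. This contradicts the definition of $\bar\lambda$. Hence $\bar\lambda=\infty$ and $u_y\ge0$. The remaining assertions follow from Theorems \ref{ds} and \ref{reg}.
\end{proof}

\section{The profile at infinity. Proof of Theorem \ref{T1}(ii) and Corollary \ref{C1}}\label{profile}

Every $v\in\Hc$ is now nondecreasing in $y$. We put $\bar v(x')=\sup_yv(x',y)\in[0,\infty]$.

\begin{proposition}\label{horn}
The function $\bar u$ is a constant, possibly $+\infty$.
\end{proposition}

\begin{proof}
For $L>0$ let
\[
\varphi(y)=\eps L(1-y/L)^{3/2},\qquad K_L=\{(x',y):0\le y\le L,\ |x'|\le\varphi(y)\}=LK_1 .
\]
We have $\varphi\varphi''=\frac34\eps^2(1-y/L)$ and $(\varphi')^2=\frac94\eps^2(1-y/L)$. So we can fix $\eps=\eps(p,N)>0$ such that
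\begin{equation}\label{phi}
\min\{1,p-1\}\,\varphi\varphi''\ge\tfrac{N-2}4(\varphi')^4\qquad\text{on }(0,L).
\end{equation}
Define
\[
\omega(L)=\sup\big\{(v(X)-\bar v(0))^+:\ v\in\Hc,\ X\in K_L\big\}.
\]
Since $\Hc$ is uniformly Lipschitz on strips, $\omega$ is continuous and $\omega(0^+)=0$. We shall prove that, for each $L_1$, the positive values of $\omega$ on $(0,L_1]$ are bounded away from zero. Then $\omega\equiv0$. The sets $K_L$ exhaust $\overline{\R^N_+}$, so $u(X)\le\bar u(\tilde x)$ for all $X$ and $\tilde x$, which is the assertion.

Let $L\le L_1$ and $\omega=\omega(L)>0$. The map $v\mapsto\bar v(0)$ is lower semicontinuous, so the supremum is attained at some $v$ and $X_0=(x_0',y_0)$. Put $t=\bar v(0)$, so that $v(X_0)=t+\omega$. Since $\Hc$ is translation invariant,
\begin{equation}\label{below}
v(x',y)-\omega\le\bar v(\tilde x)\qquad\text{whenever }0\le y\le L,\ |x'-\tilde x|\le\varphi(y).
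\end{equation}

\emph{Step 1. First bounds.} Here the constants may depend on $L_1$. We have
\begin{equation}\label{omphi}
\omega\le v(x_0',y_0)-v(0,y_0)\le C\varphi(y_0),
\end{equation}
so $y_0<L$. Also $y_0>0$, because $v(X_0)>0$. If $t$ were very small, so would be $v(0,1)$. Lemma \ref{small} would then give $t\ge v(0,L_1+1)>v(X_0)$. Hence $c\le t<t+\omega\le C$.

\smallskip
\emph{Step 2. We have $|x_0'|=\varphi(y_0)$ and $\nabla v(X_0)\ne0$.}

Let $W(x',y)=\bar v(x')$ on $\R^N$. It is the increasing limit of the $p$-superharmonic functions $v^n(x',y)=v(x',y+n)$. By Dini's argument and the weak comparison principle, $W$ lies above any $p$-harmonic function on a bounded domain that it dominates on the boundary.

Let $\mathcal B\subset\R^N$ be the ball with centre $(x_0',0)$ and radius $\varphi(y_0)$. By \eqref{below}, $W\ge t$ on $\overline{\mathcal B}$. Near the centre, $W\ge t+\omega/2$. Comparison with a radial $p$-harmonic function gives $W\ge t+c\operatorname{dist}(\cdot,\partial\mathcal B)$ in $\mathcal B$ for some $c>0$. Since $W(0)=t$, the origin lies on $\partial\mathcal B$.

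Suppose that $\nabla v(X_0)=0$. Then \eqref{below} gives $W(h)\ge v(x_0'+h',y_0)-\omega=t-o(|h|)$. If $e$ is the inner normal of $\mathcal B$ at $0$, it follows that
\[
W(h)\ge t+c\,(h\cdot e)^+-o(|h|)\qquad\text{as }h\to0 .
\]
Let $H$ be $p$-harmonic in $B_1$ with boundary values $(h\cdot e)^+$, so that $H(0)>0$. Comparison in $B_r$ gives $W(0)\ge t+r(cH(0)-o(1))>t$ for small $r$, a contradiction.

\smallskip
\emph{Step 3. A test function for $W$.}

By Step 2, $v$ is $C^2$ near $X_0$. Write $\varphi_0,\varphi_0',\varphi_0''$ for the values at $y_0$. Put
\[
\nu_0=-\frac{x_0'}{|x_0'|},\qquad\Lambda=\sqrt{1+(\varphi_0')^2},\qquad b=\frac{\Lambda-1}{\varphi_0},
\]
and let $\Pi$ be the orthogonal projection onto the horizontal vectors orthogonal to $\nu_0$. Define
\[
\nu(x')=\frac{\nu_0+b\Pi(x'-x_0')}{|\nu_0+b\Pi(x'-x_0')|},\qquad
T(x',y)=\Big(x'+\varphi(y)\nu(x'),\ y-y_0-\varphi_0'\,\nu_0\cdot(x'-x_0')\Big).
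\]
Then $T(X_0)=0$. The differential $DT(X_0)$ is multiplication by $\Lambda$ on the range of $\Pi$, and it maps
\[
\nu_0\mapsto\nu_0-\varphi_0'e_N,\qquad e_N\mapsto\varphi_0'\nu_0+e_N .
\]
So it is $\Lambda$ times a rotation. The function $\psi=v\circ T^{-1}-\omega$ is $C^2$ near $0$. By \eqref{below}, $\psi\le W$ there, and $\psi(0)=t=W(0)$.

The point $X_0$ maximizes $v$ on $K_L$. Hence $\nabla v(X_0)=-\beta(\nu_0+\varphi_0'e_N)$ with $\beta>0$, and so $\nabla\psi(0)=-\beta\nu_0$. Let $Y_n$ minimize $v^n-\psi+|X|^4$ on a small closed ball around $0$. Since $v^n\uparrow W$, we have $Y_n\to0$ and $v^n(Y_n)\to t$. For large $n$, $\nabla v^n(Y_n)\ne0$, so $v^n$ is $C^2$ near $Y_n$ and $f(v^n)\le-\Delta_p(\psi-|X|^4)$ at $Y_n$. In the limit,
\begin{equation}\label{visc}
-\Delta_p\psi(0)\ge f(t).
\end{equation}

\emph{Step 4. Conclusion.} At $X_0$ we have $D^2(\nu_0\cdot T)=\varphi_0''\,e_N\otimes e_N-b^2\varphi_0\Pi$. Also $\Delta_pv=|\nabla v|^{p-2}\operatorname{tr}(\mathsf AD^2v)$, where $\mathsf A=I+(p-2)|\nabla v|^{-2}\nabla v\otimes\nabla v$. Since $DT(X_0)$ is conformal and $\Pi\nabla v(X_0)=0$, the chain rule gives
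\[
\Delta_pv(X_0)=\Lambda^p\Delta_p\psi(0)-\beta|\nabla v(X_0)|^{p-2}\big[\mathsf A_{NN}\varphi_0''-(N-2)b^2\varphi_0\big].
\]
Here $\mathsf A_{NN}\ge\min\{1,p-1\}$ and $b^2\varphi_0\le(\varphi_0')^4/(4\varphi_0)$, so the bracket is nonnegative by \eqref{phi}. With \eqref{visc} we obtain
\[
f(t+\omega)\ge\Lambda^pf(t).
\]
By Step 1, $t$ and $t+\omega$ lie in a fixed interval on which $f$ is positive and Lipschitz. Therefore $(\varphi_0')^2\le C\omega$. On the other hand, \eqref{omphi} gives
\[
(\varphi_0')^2=\tfrac94\eps^2\Big(\frac{\varphi_0}{\eps L}\Big)^{2/3}\ge c\,\omega^{2/3}.
\]
So $\omega\ge c(L_1)>0$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}(ii)]
If the constant $\bar u$ were finite, then $u(x',y+n)\to\bar u$ in $C^1_{loc}$ and $f(\bar u)=0$, contrary to $(H)$. So $u\to\infty$ as $y\to\infty$, locally uniformly in $x'$ by Dini's theorem. For each $t>0$, condition \eqref{tm} holds with some $m>0$, and $u>t$ on arbitrarily large balls. Lemma \ref{slide} gives $u\ge t$ for $y\ge R$, and $F(t)\le2u_y(0,0)^p$. Since $t$ is arbitrary, both claims follow.
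\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
If $F(\infty)<\infty$, let $g'=\big(p'(F(\infty)-F(g))\big)^{1/p}$ with $g(0)=0$. Then $u=g(y)$ solves \eqref{P}. The rest follows from Theorem \ref{T1}(ii), since $t^q$ satisfies $(H)$ and is not integrable.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{bcn}

By Theorem \ref{bcnknown} we may assume $u_y\ge0$. The limit $w(x')=\lim_{y\to\infty}u(x',y)$ solves $-\Delta w=f(w)$ and has bounded gradient. It is enough to show that $w$ is constant. Then $w=\sup u$ and $f(\sup u)=0$, and Theorem \ref{bcnknown} applies.

Suppose that $w$ is not constant. Let $\ell$ be the Lipschitz constant of $f$ on $[0,\sup u]$, and let $d=w-u\ge0$. We have $|\Delta d|\le\ell d$, and $d=w>0$ on the boundary, so $d>0$. Also $|\Delta\partial_iw|\le\ell|\partial_iw|$. The Harnack inequality and the interior gradient estimate give $K$ and $C$, depending only on $N$ and $\ell$, such that
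\begin{equation}\label{har}
d(x_1',y)\le Ce^{(K-1)|x_1'-x_0'|}d(x_0',y)\quad(y\ge1),\qquad|D^2w(x')|\le C\sup_{B_1(x')}|\nabla w| .
\end{equation}

\emph{Step 1. For each $L\ge1$ there is $r_L>0$ such that $u(x',y)<w(x'+h)$ for $y\le L$ and $|h|\le r_L$.}

Suppose that $f(0)\ne0$. For any limit $(u_\infty,w_\infty)$ of horizontal translates we have $w_\infty\not\equiv0$. So $w_\infty-u_\infty>0$ in $\R^N_+$ by the strong maximum principle. Hence $\inf_{x'}d(x',L)>0$, and the claim follows because $\nabla w$ is bounded.

Suppose that $f(0)=0$. Then $|\Delta w|\le\ell w$, so $|\nabla w|\le Cw$. Since $0\le u\le w$ and $|\Delta u|\le\ell w$, the boundary gradient estimate gives $u(x',y)\le Cy\,w(x')$ for $y\le1$. So $d\ge w/2$ at some fixed small height, and $d(x',L)\ge c_Lw(x')$ by the Harnack inequality. The claim follows from $|\nabla w|\le Cw$.

\smallskip
\emph{Step 2. The first contact.} Let $s_0\le\min\{1,r_1\}$ be small, to be fixed in terms of $N$ and $\ell$. For $L>1$, $\theta\in(0,1]$ and $s\in(0,s_0]$, put
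\[
\rho_s(x',y)=s\,(1-y/L)^2e^{-\theta\sqrt{1+|x'|^2}} .
\]
We claim that, if $\theta$ is small in terms of $L$, then for $s=s_0$
\begin{equation}\label{claim}
u(X)<w(x'+h)\qquad\text{whenever }1\le y\le L,\ |h|\le\rho_s(X).
\end{equation}
By Step 1, a violation needs $|h|>r_L$, which confines $X$ to a compact set. So if the claim is false, there is a least $s>0$ for which \eqref{claim} fails. Write $\rho=\rho_s$. Then \eqref{claim} holds with $\le$, and there is equality at some $X_0=(x_0',y_0)$ and $h_0$. We have $y_0<L$ since $|h_0|>r_L$, and $y_0>1$ since $s_0\le r_1$. Put $\tilde x=x_0'+h_0$ and $\rho_0=\rho(X_0)$.

\smallskip
\emph{Step 3. We have $\nabla w(\tilde x)\ne0$ and $|D^2w(\tilde x)|\le C|\nabla w(\tilde x)|$, with $C=C(N,\ell)$.}

Let $G>0$ be the maximum of $|\nabla w(x')|e^{-K|x'-x_0'|}$, attained at $x_1'$. By \eqref{har}, $|D^2w(x')|\le CGe^{K|x'-x_0'|}$ everywhere. In particular $|D^2w|\le C|\nabla w(x_1')|$ on $B_1(x_1')$. Put $\rho_1=\rho(x_1',y_0)\ge\rho_0e^{-|x_1'-x_0'|}$. Use the non-strict form of \eqref{claim} at $(x_1',y_0)$, with $h$ of length $\rho_1$ opposite to $\nabla w(x_1')$. For small $s_0$, Taylor's formula gives
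\[
d(x_1',y_0)\ge w(x_1')-w(x_1'+h)\ge\tfrac12\rho_1|\nabla w(x_1')|\ge\tfrac12\rho_0Ge^{(K-1)|x_1'-x_0'|}.
\]
By \eqref{har}, $d(X_0)\ge c\rho_0G$. On the other hand,
\[
d(X_0)=w(x_0')-w(\tilde x)\le\rho_0\big(|\nabla w(\tilde x)|+Cs_0G\big).
\]
For small $s_0$ we conclude that $|\nabla w(\tilde x)|\ge cG/2$. Since $|D^2w(\tilde x)|\le CG$, this proves Step 3.

\smallskip
\emph{Step 4. Conclusion.} The point $\tilde x$ minimizes $w$ on $\overline{B_{\rho_0}(x_0')}$ and is not critical. So $h_0=\rho_0e$, where $e=-\nabla w(\tilde x)/|\nabla w(\tilde x)|$. The function $w(x'+\rho(X)e)-u(X)$ has a local minimum at $X_0$, and $\Delta w(\tilde x)=-f(u(X_0))=\Delta u(X_0)$. Therefore
\[
0\le2\nabla_{x'}\rho\cdot\nabla w_e+|\nabla\rho|^2w_{ee}-|\nabla w|\,\Delta\rho ,
\]
with $\rho$ evaluated at $X_0$ and $w$ at $\tilde x$. Now
\[
|\nabla_{x'}\rho|\le\theta\rho,\qquad|\Delta_{x'}\rho|\le N\theta\rho,\qquad\rho_y^2=2\rho\rho_{yy},\qquad\rho_{yy}\ge2\rho/L^2 .
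\]
With Step 3 we get $(1-Cs_0)\rho_{yy}\le C\theta\rho$. This is false if $Cs_0\le1/2$ and $C\theta<L^{-2}$. So \eqref{claim} holds for $s=s_0$, and $s_0$ does not depend on $L$.

Letting $\theta\to0$, then $L\to\infty$, then $y\to\infty$, we obtain $w(x')\le w(x'+h)$ for all $x'$ and $|h|<s_0$. So $w$ is constant, a contradiction.\qed

\section{A solution unbounded on a strip. Proof of Theorem \ref{T3}}\label{example}

It is enough to treat $N=16$, since dummy variables can be added. We write $X=(x,z)\in\R^{10}\times\R^6$, with $y=z_6$ and $r=|x|$. The scalar product of $L^2(\R^6,dz)$ is $\langle\cdot,\cdot\rangle$.

\subsection{The ansatz}
Let $\sigma_i$ be the reflection $z_i\mapsto-z_i$, and let $D=\{z_1>0,\ z_6>0\}$. For a function $v$ on $\R^{16}$ put
\[
\mathcal Sv=v+v\circ\sigma_1-v\circ\sigma_6-v\circ\sigma_1\sigma_6,\qquad
\mathcal R(v)=\mathbf 1_D\big((\mathcal Sv)^2-\mathcal S(v^2)\big).
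\]
Suppose that $v\in W^{2,s}_{loc}(\R^{16})$ for all finite $s$, and that
\begin{equation}\label{veq}
\Delta v+v^2+\mathcal R(v)=0\qquad\text{in }\R^{16}.
\end{equation}
Then $u=\mathcal Sv$ is even in $z_1$, odd in $z_6$, and satisfies $-\Delta u=u^2$ in $D$. So it solves this equation in $\R^{16}_+$, vanishes on the boundary, and is smooth up to the boundary.

For $a=(a_0,\dots,a_6)=(\mu,\xi)\in(0,\infty)\times\R^6$ let
\[
U_a(z)=\mu^{-2}U\Big(\frac{z-\xi}\mu\Big),\qquad Z_j=\frac{\partial U_a}{\partial a_j}\quad(0\le j\le6),\qquad Z_7=\mu^{-3}Z\Big(\frac{z-\xi}\mu\Big).
\]
The $Z_j$ are mutually orthogonal, and $n_j=\langle Z_j,Z_j\rangle$ does not depend on $a$. Moreover $(\Delta_z+2U_a)Z_j=\kappa_j^2\mu^{-2}Z_j$, where $\kappa_7=\kappa$ and $\kappa_j=0$ for $j\le6$. Put
\[
\xi^*=(1,0,0,0,0,2),\qquad\Gamma=24\big(2^{-4}-4^{-4}-20^{-2}\big)>0,\qquad K=2\Gamma\langle U,U\rangle/n_0 .
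\]
The three terms of $\Gamma$ are the inverse fourth powers of the distances from $\xi^*$ to its reflections. For small $\eps>0$ define
\[
\mu_0=K^{-1/2}\eps V(\eps r),\qquad\delta=(\eps^{-2}+r^2)^{-1/2},\qquad\varrho=(\delta^2+|z-\xi^*|^2)^{1/2}.
\]
By Theorem \ref{bubble}(b), $-\Delta\mu_0=K\mu_0^3$, $\mu_0'\le0$, and $\mu_0$ is comparable to $\delta\le\eps$. The equation gives $|\nabla\mu_0|\le C\delta^2$ and $|D^2\mu_0|\le C\delta^3$, and $\delta$ obeys the same bounds. Direct computation gives
\begin{equation}\label{basic}
-\Delta\delta^\beta\ge\beta(8-\beta)\delta^{\beta+2}\quad(0<\beta<8),\qquad\int_{\R^6}\varrho^{-s}dz=C_s\delta^{6-s}\quad(s>6).
\end{equation}

A radial map $a\in W^{2,\infty}(\R^{10};\R^7)$ is called \emph{admissible} if, with $a^0=(\mu_0,\xi^*)$,
\begin{equation}\label{adm}
|a-a^0|\le\delta^{3/2},\qquad|\nabla(a-a^0)|\le\delta^{5/2},\qquad|D^2(a-a^0)|\le\delta^{7/2}.
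\end{equation}
From now on $U_a$ and $Z_j$ are evaluated at $a=a(x)$. For admissible $a$, the quantity $\mu^2+|z-\xi|^2$ is comparable to $\varrho^2$, and
\begin{equation}\label{Zest}
U_a\le C\delta^2\varrho^{-4},\qquad\delta^{-1}|Z_j|+|\partial_aZ_j|+\delta^{-2}|\nabla_xZ_j|+\delta^{-3}|\Delta_xZ_j|\le C\varrho^{-4}.
\end{equation}

We look for $v=U_a+\chi$ with $\chi=e(x)Z_7+\phi$. Equation \eqref{veq} becomes
\begin{equation}\label{phieq}
-\Delta\phi-2U_a\phi=h+\sum_{j=0}^6\Delta a_j\,Z_j+(\Delta e+\kappa^2\mu^{-2}e)Z_7,
\end{equation}
where $h=h_1+h_2+\chi^2+\mathcal R(v)$ and
\[
h_1=\sum_{i,l=0}^6\frac{\partial^2U_a}{\partial a_i\partial a_l}\nabla a_i\cdot\nabla a_l,\qquad h_2=2\nabla e\cdot\nabla_xZ_7+e\,\Delta_xZ_7 .
\]

\subsection{The linear problem}
Put $B=\delta^{15/4}\varrho^{-9/4}$ and
\[
\|\phi\|_*=\sup\frac{|\phi|+\delta|\nabla\phi|}B,\qquad\|g\|_{**}=\operatorname*{ess\,sup}\frac{|g|}{\delta^4\varrho^{-4}} .
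\]
With $\pi_j(x)=\langle\phi,Z_j\rangle$, define
\begin{gather*}
\mathcal L\phi=-\Delta\phi-2U_a\phi+(\kappa^2+1)\mu^{-2}\sum_{j=0}^7\frac{\pi_j}{n_j}Z_j,\\
\mathcal C_j(\phi)=2\langle\nabla_x\phi,\nabla_xZ_j\rangle+\langle\phi,\Delta_xZ_j\rangle .
\end{gather*}
By \eqref{basic} and \eqref{Zest},
\begin{equation}\label{proj}
|\langle g,Z_j\rangle|\le C\delta^3\|g\|_{**},\qquad|\pi_j|+|\mathcal C_j(\phi)|\le C\delta^{9/2}\|\phi\|_* .
\end{equation}
If $\mathcal L\phi=g$ and both norms are finite, pairing with $Z_j$ gives
\begin{equation}\label{pieq}
-\Delta\pi_j+(\kappa^2+1-\kappa_j^2)\mu^{-2}\pi_j=\langle g,Z_j\rangle-\mathcal C_j(\phi)\qquad\text{in }\R^{10}.
\end{equation}

\begin{lemma}\label{linear}
There is $C_0$ with the following property. If $\eps$ is small, $a$ is admissible and $\|g\|_{**}<\infty$, then $\mathcal L\phi=g$ has exactly one solution with $\|\phi\|_*<\infty$. It satisfies $\|\phi\|_*\le C_0\|g\|_{**}$.
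\end{lemma}

\begin{proof}
\emph{Step 1. Barriers.} Let $\phi$ be a solution with $\|\phi\|_*<\infty$. Apply the maximum principle to \eqref{pieq}, with barrier $\delta^5$. By \eqref{proj} we get $|\pi_j|\le C\delta^5(\|g\|_{**}+\eps^{3/2}\|\phi\|_*)$. Hence
\begin{equation}\label{gt}
-\Delta\phi-2U_a\phi=\tilde g,\qquad\|\tilde g\|_{**}\le C(\|g\|_{**}+\eps^{3/2}\|\phi\|_*).
\end{equation}
We have $-\Delta_z\varrho^{-9/4}\ge c\varrho^{-17/4}$. The terms of $\Delta B$ in which an $x$-derivative falls on $\varrho$ are $O(\delta^4\varrho^{-2}B)$. With \eqref{basic} we obtain, for small $\eps$,
\begin{equation}\label{Bsup}
-\Delta B\ge c(\delta^2+\varrho^{-2})B\ge c\,\delta^4\varrho^{-4}.
\end{equation}
Also $U_a\le C(\delta/\varrho)^2\varrho^{-2}$, and $\phi$ tends to zero at infinity. We apply the maximum principle in $\R^{16}$ with barrier $B$, and then the gradient estimate on balls of radius $\delta/2$. This gives
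\begin{equation}\label{inner}
\|\phi\|_*\le C\sup\Big(\frac{\delta^2}{\varrho^2}\,\frac{|\phi|}B\Big)+C\|g\|_{**}.
\end{equation}

\emph{Step 2. The a priori estimate.} If it fails, there are $\eps_n\to0$, admissible maps, and solutions with $\|\phi_n\|_*=1$ and $\|g_n\|_{**}\to0$. By \eqref{inner} there are points $(x_n,z_n)$ at which $\varrho\le C\delta$ and $|\phi_n|\ge cB$. Let $(\mu_n,\xi_n)$ be the value of the $n$-th map at $x_n$, and put
\[
\Phi_n(t,\zeta)=\mu_n^{-3/2}\phi_n(x_n+\mu_nt,\ \xi_n+\mu_n\zeta).
\]
We use $|\nabla a|\le C\delta^2$, \eqref{gt}, the bound on $\pi_j$, and dominated convergence. A subsequence converges to $\Phi\not\equiv0$ with
\[
\Delta\Phi+2U(\zeta)\Phi=0\ \text{ in }\R^{16},\qquad|\Phi|\le C(1+|\zeta|)^{-9/4},
\]
and $\Phi(t,\cdot)$ is orthogonal to $Z$ and to the kernel of $-\Delta-2U$ for every $t$.

Thus $|\Delta\Phi|\le C(1+|\zeta|)^{-25/4}$. By Liouville's theorem, $\Phi$ is the Newtonian potential of $-\Delta\Phi$. Comparison with $(1+|\zeta|^2)^{-7/4}$ and interior estimates show that $\Phi$ and its first two derivatives are $O((1+|\zeta|)^{-7/2})$. So $m(t)=\int\Phi^2d\zeta$ is bounded and $C^2$. Replacing $\Phi$ by a limit of translates in $t$, we may assume that $m$ attains a positive maximum. At that point
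\[
0\ge\tfrac12\Delta m=\int|\nabla_t\Phi|^2d\zeta+\int\big(|\nabla_\zeta\Phi|^2-2U\Phi^2\big)d\zeta .
\]
By orthogonality and Theorem \ref{bubble}(a), the last integral is positive. This contradiction proves the estimate, and with it uniqueness.

\smallskip
\emph{Step 3. Existence.} By the estimate and a limiting argument, we may assume that $g=0$ for large $r$. In this step constants may depend on $g$ and $\eps$. For each $x$, the operator $\mathcal L+\Delta_x$ is symmetric and nonnegative on $L^2(\R^6)$. So the form of $\mathcal L$ dominates $\int|\nabla_x\phi|^2$. By the Poincar\'e inequality in $x$, it is coercive on $H^1_0(\{r<R\})$. Let $\phi_R$ be the solution in that space.

Put $m_R(x)=\|\phi_R(x,\cdot)\|_{L^2}$. Test with $\eta(x)(m_R^2+\theta)^{-1/2}\phi_R$, where $\eta\ge0$, and let $\theta\to0$. This gives Kato's inequality $-\Delta m_R\le\|g(x,\cdot)\|_{L^2}$. Hence $m_R\le C\delta^8$, uniformly in $R$.

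As $R\to\infty$ we obtain a solution $\phi$ with $\|\phi(x,\cdot)\|_{L^2}\le C\delta^8$. In particular $|\pi_j|\le C\delta^8$. Local estimates on balls of radius $\delta/2$ give $|\phi|\le C\delta^2$, and show that $\phi\to0$ at infinity. Then $|\Delta\phi|\le C\delta^4\varrho^{-4}$. By \eqref{Bsup} and the gradient estimate, $\|\phi\|_*<\infty$.
\end{proof}

\subsection{The error}
Let $M>0$ be a constant, to be fixed. Let $\mathcal K$ be the set of $C^1$ triples $(a,e,\phi)$, radial in $x$, such that
\[
a\text{ is admissible},\qquad|e|+\delta|\nabla e|\le\delta^{15/4},\qquad\|\phi\|_*\le M .
\]
For such a triple put $c_j=\big(\langle h,Z_j\rangle-\mathcal C_j(\phi)\big)/n_j$. In what follows $\eps$ is small in terms of $M$, and then all constants are independent of $\eps$, $M$ and the triple.

\begin{lemma}\label{error}
We have $\|h\|_{**}\le C$ and
\[
c_0=K\mu^3+O(\delta^{15/4}),\qquad c_j=O(\delta^{15/4})\quad(1\le j\le6),\qquad c_7=g_1+g_2,
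\]
where $|g_1|\le C\delta^3$ and $|\nabla g_1|+|g_2|\le C\delta^4$.
\end{lemma}

\begin{proof}
By \eqref{Zest}, $|\chi|\le C\delta^3\varrho^{-9/4}$ and
\[
|h_1|\le C\delta^4\varrho^{-4},\qquad|h_2|\le C\delta^{19/4}\varrho^{-4},\qquad\chi^2\le C\delta^{11/2}\varrho^{-4}.
\]
Let $\psi=\mathcal Sv-v$. In $D$, each of the three reflections of $v$ is $O(\delta^2(1+\varrho)^{-9/4})$, so
\[
\mathcal R(v)=2(U_a+\chi)\psi+O\big(\delta^4(1+\varrho)^{-9/2}\big).
\]
For $|z-\xi^*|\le1/2$, the formula for $U$ and \eqref{adm} give $\psi=\Gamma\mu^2+O(\delta^2\varrho)$. Hence, in all of $\R^{16}$,
\[
\mathcal R(v)=2\Gamma\mu^2U_a+h_3,\qquad|h_3|\le C\delta^4\varrho^{-4}\min\{\varrho,1\}.
\]
This proves $\|h\|_{**}\le C$. By \eqref{basic} and \eqref{proj}, the terms $\chi^2$, $h_3$ and $\mathcal C_j(\phi)$ contribute $O(\delta^4)$ to each $c_j$.

The term $h_2$ contributes $O(\delta^{15/4})$ for $j\le6$. For $j=7$ it contributes $O(\delta^4)$, because $\langle\nabla_xZ_7,Z_7\rangle=\frac12\nabla n_7=0$.

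The Gram matrix $\langle\partial_{a_i}U_a,\partial_{a_j}U_a\rangle$ is constant in $a$, so its Christoffel symbols $\langle\partial_{a_i}\partial_{a_l}U_a,\partial_{a_j}U_a\rangle$ vanish. Thus $\langle h_1,Z_j\rangle=0$ for $j\le6$. Since $\langle U_a,U_a\rangle=\mu^2\langle U,U\rangle$, we have $\langle U_a,Z_0\rangle=\mu\langle U,U\rangle$ and $\langle U_a,Z_j\rangle=0$ for $1\le j\le6$. This gives the formulas for $c_0,\dots,c_6$.

Finally, by scaling,
\[
g_1:=\frac{\langle h_1+2\Gamma\mu^2U_a,Z_7\rangle}{n_7}=\gamma\mu^3+\mu^{-1}\sum_{i,l}\gamma_{il}\nabla a_i\cdot\nabla a_l
\]
with constant coefficients. Its bounds follow from \eqref{adm}.
\end{proof}

\subsection{The equations for the parameters}
Given $(a,e,\phi)\in\mathcal K$, we define radial functions $\hat a=(\mu_0+\nu,\hat\xi)$ and $\hat e$ by
\begin{align}
\Delta\nu+3K\mu_0^2\nu&=-c_0+K\mu_0^3+3K\mu_0^2(\mu-\mu_0),&&\nu(0)=0,\label{nu}\\
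\Delta\hat\xi_j&=-c_j\quad(1\le j\le6),&&\hat\xi(\infty)=\xi^*,\label{xi}\\
\Delta\hat e+\kappa^2\mu^{-2}\hat e&=-c_7,&&\hat e(0)=0.\label{e}
\end{align}
Equations \eqref{nu} and \eqref{e} are solved as initial value problems in $r$, with zero derivative at the origin.

\begin{lemma}\label{ode}
For small $\eps$, $\hat a$ is admissible and $|\hat e|+\delta|\nabla\hat e|\le\delta^{15/4}$.
\end{lemma}

\begin{proof}
By Lemma \ref{error} and \eqref{adm}, the right-hand sides of \eqref{nu} and \eqref{xi} are $O(\delta^{15/4})$. By \eqref{basic}, $|\hat\xi-\xi^*|\le C\delta^{7/4}$.

In the variable $t=\eps r$, the function $\tilde\nu=\eps^{-7/4}\nu$ satisfies $\Delta\tilde\nu+3V^2\tilde\nu=O((1+t)^{-15/4})$. It is therefore bounded in $C^1$ on bounded intervals. In the variable $s=\log t$ the equation reads
\[
\tilde\nu_{ss}+8\tilde\nu_s+(21+o(1))\tilde\nu=O(e^{-7s/4})\qquad\text{as }s\to\infty .
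\]
The limiting characteristic roots are $-4\pm i\sqrt5$. Variation of constants and Gronwall's inequality give $\tilde\nu=O(e^{-7s/4})$, that is, $|\nu|\le C\delta^{7/4}$.

So $b=\hat a-a^0$ satisfies $|b|\le C\delta^{7/4}$ and $|\Delta b|\le C\delta^{15/4}$. From $b'(r)=r^{-9}\int_0^rt^9\Delta b\,dt$ we get $|\nabla b|\le C\delta^{11/4}$ and $|D^2b|\le C\delta^{15/4}$. As $\delta\le\eps$, this implies \eqref{adm} for small $\eps$.

We turn to $\hat e$. Put $Q=\kappa^2\mu^{-2}-\frac{63}4r^{-2}$. Fix $A_0\ge1$ so large that $Q$ is comparable to $\delta^{-2}$ for $r\ge r_0=A_0\eps$. On $[0,r_0]$, rescaling $r$ by $\eps$ in \eqref{e} gives $|\hat e|+\eps|\hat e'|\le C\eps^5$. For $r\ge r_0$, the function $q=r^{9/2}\hat e$ solves
\[
q''+Q(q-q_1)=-r^{9/2}g_2,\qquad q_1=-r^{9/2}g_1/Q .
\]
Since $\mu'\le\mu_0'+\delta^{5/2}\le\delta^{5/2}$, we have $Q'/Q\ge-C\delta^{3/2}$. Also $|Q'|/Q\le C/r$, so $|q_1|+r|q_1'|\le Cr^{9/2}\delta^5$. Differentiating $\mathcal F=\big((q')^2/Q+(q-q_1)^2\big)^{1/2}$, we find
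\[
\mathcal F'\le C\delta^{3/2}\mathcal F+r^{9/2}|g_2|Q^{-1/2}+|q_1'|\le C\delta^{3/2}\mathcal F+Cr^{-1/2}(r\delta)^4 .
\]
Here $\int_0^\infty\delta^{3/2}dr\le C$, the function $r\delta$ is increasing, and $\mathcal F(r_0)\le Cr_0^{9/2}\eps^5$. Gronwall's inequality gives $\mathcal F\le Cr^{9/2}\delta^4$. Hence $|\hat e|+\delta|\hat e'|\le C\delta^4\le\delta^{15/4}$.
\end{proof}

\subsection{Conclusion}
By Lemma \ref{error} and \eqref{Zest}, the function $g=h-\sum_{j=0}^7c_jZ_j$ satisfies $\|g\|_{**}\le C_1$, with $C_1$ independent of $M$. Let $\hat\phi$ be the solution of $\mathcal L\hat\phi=g$ given by Lemma \ref{linear}. It is radial in $x$ by uniqueness. Fix $M=C_0C_1$, and then fix $\eps$ small. The map
\[
\mathcal T(a,e,\phi)=(\hat a,\hat e,\hat\phi)
\]
sends $\mathcal K$ into itself.

The set $\mathcal K$ is closed and convex in the Fr\'echet space $C^1_{loc}$. The image of $\mathcal T$ is relatively compact, because $\Delta\hat a$, $\Delta\hat e$ and $\Delta\hat\phi$ are locally uniformly bounded.

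To see that $\mathcal T$ is continuous, take a convergent sequence in $\mathcal K$. Then $\Delta a$ converges weakly-$*$. It enters $h$ and $c_j$ linearly, with coefficients that converge locally uniformly, and the integrals in $z$ are dominated. So $h$, $c_j$ and $g$ converge weakly-$*$ in $L^\infty_{loc}$. Every limit point of the images therefore solves the linear problems associated with the limit triple, and these have unique solutions.

By the Schauder--Tychonoff theorem, $\mathcal T$ has a fixed point $(a,e,\phi)$. There \eqref{nu}--\eqref{e} read
\[
\Delta a_j=-c_j\quad(0\le j\le6),\qquad\Delta e+\kappa^2\mu^{-2}e=-c_7 .
\]
By the definition of $c_j$, the right-hand side of \eqref{pieq} is zero. Since $\pi_j\to0$ at infinity, $\pi_j=0$ for all $j$. So $\mathcal L\phi=g$ is exactly \eqref{phieq}, and $v=U_a+\chi$ solves \eqref{veq}.

Let $u=\mathcal Sv$. We have $|\chi|\le C\delta^3\varrho^{-9/4}$, which tends to zero at infinity. In $\{z_6>0\}$ the two negative bubbles in $\mathcal SU_a$ are $O(\delta^2(1+|z|)^{-4})$. So $u$ is superharmonic in $\R^{16}_+$, vanishes on the boundary, and satisfies $\liminf_{|X|\to\infty}u\ge0$. Hence $u\ge0$. Moreover
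\[
u(x,\xi(x))=24\mu(x)^{-2}+O(1)\to\infty\qquad\text{as }|x|\to\infty,
\]
while $\xi_6(x)\to2$. Thus $u>0$ by the strong maximum principle, and $u$ is unbounded in $\Sigma_3$. Finally $u=O(y^{-9/4})$ as $y\to\infty$. This proves Theorem \ref{T3}.\qed

\end{document}
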